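\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GrAut}{GrAut}
\DeclareMathOperator{\tails}{tails}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\newcommand{\RH}{R\mathcal{H}om}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
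\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\w}{\omega}
\newcommand{\bchi}{\bar\chi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Artin's Conjecture in Non-negative Kodaira Dimension]
{Graded Isolated Singularities and Artin's Conjecture for Noncommutative
Surfaces of Non-negative Kodaira Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove Artin's conjecture on the birational classification of
noncommutative surfaces for every noncommutative smooth projective surface having
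a non-zero plurigenus, over an uncountable algebraically closed field of
characteristic $0$. If the Kodaira dimension is positive, or if the canonical
bimodule is torsion, then the function field is finite over its center. In
particular, noncommutative projective K3 surfaces and surfaces of general type are
birationally PI. We apply this to AS-Gorenstein graded isolated singularities of
dimension $3$.
\end{abstract}

\maketitle

\section{Introduction}

A graded isolated singularity in the sense of Ueyama \cite{U} is a noetherian
graded algebra $A$ such that $\tails A$ has finite global dimension. Such an
algebra is a homogeneous coordinate ring of a smooth noncommutative projective
scheme. Mori and Ueyama \cite{MU} obtained examples from ample group actions on
AS-regular algebras. For actions of homological determinant $1$, these examples
are AS-Gorenstein of positive Gorenstein parameter, so they correspond to Fano
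varieties. Since most varieties are not Fano, one would like to know what happens
for the other signs of the canonical class. For instance, is there a genuinely
noncommutative projective K3 surface, or surface of general type?

This is part of the central problem on noncommutative surfaces. The function
field $D$ of a noetherian connected graded domain $A$ is the degree zero part of
its graded quotient ring. Artin \cite[Conjecture 4.1]{A} conjectured that, if
$\GK A=3$ and $A$ is homologically well behaved, then one of the following holds:
\begin{itemize}
\item $D$ is finite over its center ($A$ is \emph{birationally PI});
\item $D$ is the quotient ring $K(t;\sigma,\delta)$ of an Ore extension of the
function field $K$ of a curve ($A$ is \emph{birationally ruled});
\item $D$ is the function field of a $3$-dimensional Sklyanin algebra.
\end{itemize}
His evidence was a heuristic argument about deformations of commutative surfaces
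(see also \cite{SV}). Much is known once the birational class is prescribed, for
example for orders \cite{CI} and for birationally commutative surfaces
\cite{RS, Si}. Toward the conjecture itself, Chan and Nyman \cite{CN} defined
noncommutative smooth projective surfaces and constructed Mori contractions from
suitable rational curves, and Chan \cite{C} showed that a two-dimensional family
of fat points forces a surface to be birationally PI. Both results start from a
given supply of curves or points.

In this paper, we show that Artin's conjecture holds for every noncommutative
smooth projective surface such that $H^0(\w^n)\neq0$ for some $n\geq1$. Moreover,
the surface is birationally PI if some $H^0(\w^n)$ has dimension at least $2$, or
if some power of $\w$ is trivial (Theorem \ref{thm.main}). We do not assume that
the surface has a point, contains a commutative curve, or deforms a commutative
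surface. For AS-Gorenstein graded isolated singularities, this covers all
Gorenstein parameters $\ell\leq0$ (Corollary \ref{cor.gor}). We do not classify
the surfaces all of whose plurigenera vanish.

The proof goes as follows. If $A$ is not birationally PI, then a suitable
one-dimensional object $F$ has only finitely many subobjects of each colength
(Section \ref{sec.points} and Lemma \ref{lem.sub}). We count them, with
multiplicities, in two ways. A local calculation shows that the count is a
quasi-polynomial in the colength, with no exceptional initial values. Globally,
the count is a Chern number, which is polynomial under the shift functor, apart
from one correction coming from Serre duality. These facts are compatible only if
$F$ has negative canonical degree (Theorem \ref{thm.neg}), and then the
plurigenera vanish. The remaining case, in which $F$ is simple, is treated in the
last section by means of a canonical cover.

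The use of a Chern class of an Ext complex to detect the diagonal of a moduli
space is due to Ellingsrud and Str{\o}mme \cite{ES}, Beauville \cite{B} and
Markman \cite{Ma}. The Euler form serves as an intersection form as in \cite{MS},
and the local structure of a noncommutative surface at a point was studied by
Van den Bergh \cite{V}.

\subsection{Terminologies and Notations}

The base field $k$ is uncountable and algebraically closed of characteristic $0$.
For a noetherian connected graded algebra $A$, we write $\cC=\tails A$ for the
category of finitely generated graded right modules modulo finite dimensional
ones, $\pi$ for the quotient functor, and $\cO=\pi A$. We put
$H^i(M)=\Ext^i(\cO,M)$ and $\Gamma_{\geq n}M=\bigoplus_{i\geq n}H^0(M(i))$. The
symbols $\hom$, $\ext^i$, $h^i$ denote dimensions, and $(-)^*$ is the graded
$k$-dual. An automorphism of the form $a\mapsto c^{\deg a}a$ is called scalar.
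Recall that $A$ is strongly noetherian if $A\otimes R$ is noetherian for every
commutative noetherian algebra $R$.

The following definition is that of \cite[Section 4]{CN}, except that we do not
require generation in degree $1$.

\begin{definition}\label{def.surf}
Let $A$ be a strongly noetherian connected graded domain with $A_n\neq0$ for
$n\gg0$. We call $\Proj A$ a \emph{noncommutative smooth projective surface} if
\begin{enumerate}
\item $A$ is a graded isolated singularity;
\item there are noetherian graded bimodules $\w$, $\w^{-1}$ inducing mutually
inverse autoequivalences of $\cC$, and $\w[3]$ is an Auslander balanced dualizing
complex;
\item $\GK M=\max\{i\mid H^i_\fm(M)\neq0\}$ for all finitely generated graded left
or right modules $M\neq0$.
\end{enumerate}
\end{definition}

We fix such an algebra $A$, with graded quotient ring $Q$ and function field
$D=Q_0$. We write $M\w$ for $M\otimes_A\w$, and $\w^n$ also for the object
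$\cO\w^n$. We set $\dim\pi M=\GK M-1$, so $H^i(M)=0$ for $i>\dim M$. Let $\cC_i$
consist of the objects of dimension $\leq i$. The rank of an object is its length
in $\cC/\cC_1$.

A \emph{point} is a simple object of dimension $0$; points are counted up to
isomorphism. A \emph{curve} is an object of dimension $1$. A curve is \emph{pure}
if it contains no point, and \emph{critical} if all its proper quotients lie in
$\cC_0$. Every curve has a critical quotient, and a finite filtration whose
factors are critical curves or points. We will use the following facts.

\begin{itemize}
\item[(D1)] (Serre duality, \cite[Appendix A]{NV}.) There are traces
$\tr_M:\Ext^2(M,M\w)\to k$ such that
$(f,g)\mapsto\tr_M(g\circ f)=(-1)^i\tr_N(f\w\circ g)$ is a perfect pairing
$\Ext^i(M,N)\times\Ext^{2-i}(N,M\w)\to k$.
\item[(D2)] (\cite[Section 2]{YZ}.) If $M$ is a finitely generated graded module
with $\GK M=d$, then all non-zero submodules of the left module $H^d_\fm(M)^*$ have
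GK-dimension $d$. If $\pi M$ is a point, then $H^1_\fm(M)^*$ is simple in
$\tails A^o$.
\item[(D3)] If $P^1,\dots,P^r$ are distinct points, then
$M\to\bigoplus_iP^i\otimes\Hom(M,P^i)^*$ is an epimorphism for every $M$. Hence
$A_m\to\prod_i\Hom_k(H^0(P^i),H^0(P^i(m)))$ is surjective for $m\gg0$. By (D2), the
same argument on the left shows that $A_m\to\Hom_k(H^0(P(-m)),H^0(P))$ is
surjective for every point $P$ and $m\gg0$.
\end{itemize}

For $0\neq a\in A_m$ with $m>0$, we put $F_a=\pi(A/aA)$. This is a pure curve,
because $\Ext^1(P,\cO(-m))\cong H^1(P\w(m))^*=0$ for every point $P$. (The functor
$\w$ preserves dimension; see Lemma \ref{lem.num}.)

\subsection{Conventions on Families}\label{sub.fam}

A \emph{family} over a quasi-projective scheme $T$ is a finitely generated graded
$\cO_T\otimes A$-module $\cM$ with locally free components $\cM_n$. Its members
are the objects $M_t\in\cC$ for $t\in T(k)$. A single object is regarded as a
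constant family. The quotients of a finitely generated graded module with a given
Hilbert function are parametrized by a projective Hilbert scheme
\cite[Theorem E4.3]{AZ2}.

Since $A$ is strongly noetherian, every family has a resolution by modules
$\cV_i\otimes A$, where the $\cV_i$ are graded vector bundles. In particular, the
local cohomology of the fibers of a family $\cN$ vanishes in degrees $\geq n$ for
some $n$ independent of $t$. If $\cV_\bullet\otimes A$ resolves $\cM_{\geq n}$ and
is generated in degrees $\geq n$, then $\mathcal{H}om(\cV_\bullet\otimes A,\cN)$ is
a complex of vector bundles whose fibers compute $\Ext^i(M_t,N_t)$. We truncate it
to a complex of vector bundles $\RH(\cM,\cN)$ in degrees $0,1,2$, compatible with
base change. If one of the families is constant, then the linear part of the
differential of a minimal model at $t$ is, up to sign, the Yoneda product with the
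Kodaira--Spencer class of the other.

Fix a countable algebraically closed field $k_0\subset k$ over which $A$ and
$\w^{\pm1}$ are defined. The images of an object under $\Aut(k/k_0)$ are called its
\emph{conjugates}. For an irreducible $k_0$-variety $T$, we call $t\in T(k)$
\emph{generic} if it lies on no proper closed $k_0$-subvariety. In a family over
$T$ defined over $k_0$, a member at a generic $t$ is called a \emph{generization}
of every member. Quotients specialize to quotients with the same Hilbert function,
so simple objects and critical curves keep these properties under generization.

For $M\in\cC$ and $n\gg0$, write $\Gamma_{\geq n}M$ as a quotient of a graded free
module $L$. Isomorphism classes of modules are the $\Aut L$-orbits in the Hilbert
scheme of $L$. Since $H^{>0}(M(i))=0$ for $i\geq n$, this scheme is formally smooth
over the deformation functor of $M$. Rosenlicht's theorem on rational quotients,
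applied to the $k_0$-closure of the orbit, gives the following.

\begin{itemize}
\item[(F1)] There is a smallest algebraically closed field $k(M)\supset k_0$ over
which $M$ is defined. We write $\tau(M)<\infty$ for its transcendence degree over
$k_0$. If $k_1\supset k_0$ is a countable algebraically closed subfield of $k$ and
the $\Aut(k/k_1)$-orbit of the isomorphism class of $M$ is countable, then
$k(M)\subset k_1$. Clearly $k(M\w)=k(M(1))=k(M)$.
\item[(F2)] In a family defined over $k_0$, the Kodaira--Spencer map at a generic
$t$ has rank $\tau(M_t)$.
\item[(F3)] If $\End M=k$, then the universal deformation space $\Def(M)$ is cut out
in $\Ext^1(M,M)$ by $\ext^2(M,M)$ equations. We call $M$ \emph{general} if
$\tau(M)=\dim\Def(M)$. A general generization of $M$ is obtained by taking a
generic point of a component of the Hilbert scheme through $\Gamma_{\geq n}M$.
\end{itemize}

\section{Numerical Invariants}

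In this section, we show that Chern numbers of Ext complexes are polynomial under
the shift functor, and we construct the complete families on which we will
evaluate them.

\subsection{The Numerical Grothendieck Group}

Put $\chi(M,N)=\sum(-1)^i\ext^i(M,N)$. By (D1), the left and right kernels of
$\chi$ on $K_0(\cC)$ agree. Let $\Num$ be the quotient by this kernel. All members
of a connected family have the same class in $\Num$.

\begin{lemma}\label{lem.num}
The group $\Num$ is free of finite rank, and there is $e\geq1$ such that
$\nu:=(e)-1$ is nilpotent on $\Num$. For $0\neq M\in\cC$, $\dim M$ is the largest
$i$ with $\nu^iM\neq0$. In particular, $\w$ preserves dimension and rank.
\end{lemma}

\begin{proof}
By \cite[Section 4]{BV}, $\mathcal D^b(\cC)$ has a strong generator. Let $\Lambda$
be its dg endomorphism algebra, which has finite dimensional cohomology. There is
$n$ such that every object $M$ is the image of a homotopy idempotent $\varpi$ on a
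twisted complex of free $\Lambda$-modules whose twisting matrix $\alpha$ is strictly
block triangular with $n$ blocks. By \cite[Theorem 1]{Sh}, the Euler class of $M$
in $HH_0(\Lambda)$ is
$\sum_l(-1)^l\operatorname{str}(\varpi[\alpha|\cdots|\alpha])$, with $l$ copies of
$\alpha$. The terms with $l\geq n$ vanish. Thus all Euler classes come from the
subcomplex $\bigoplus_{l<n}\Lambda\otimes\Lambda[1]^{\otimes l}$ of the Hochschild
complex, so they span a finite dimensional space. By \cite[Theorem 3]{Sh}, $\chi$
is a bilinear function of Euler classes. Since $\operatorname{char}k=0$, finitely
many of the functions $\chi(E,-)$ embed $\Num$ in a lattice.

Every $E$ lies in the thick subcategory generated by finitely many $\cO(-i)$.
Hence, for $j\gg0$, $|\chi(E,M(j))|$ is bounded by a constant times a finite sum of
numbers $h^0(M(j+i))$, which grow polynomially in $j$. The eigenvalues of the shift
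on $\Num$ therefore have absolute value at most $1$, so they are roots of unity by
Kronecker's theorem. This gives $e$. The same bound, together with
$\chi(E,M(je))=\sum_i\binom ji\chi(E,\nu^iM)$, gives the formula for $\dim M$.
\end{proof}

We fix $e$, and put
$$\bchi(M)=\sum_{i=0}^{e-1}\chi(\cO,M(i)),\qquad
\deg F=\bchi(\nu F)\quad(F\in\cC_1).$$
Then $\bchi(Z)>0$ for $0\neq Z\in\cC_0$, and $\deg F>0$ for every curve $F$. The
difference $\bchi(F)-\bchi(F\w^{-1})$ plays the role of the canonical degree of $F$.

\begin{lemma}\label{lem.poly}
Let $\cF$ be a family over a smooth projective variety $T$. Modulo numerical
equivalence, the Chern characters of $\RH(E,\cF)$ and $\RH(\cF,E)$ are linear
functions of the class of $E$ in $\Num$. In particular, if $E$ is a curve and is
replaced by $E(je)$, then all Chern numbers are polynomials in $j\in\ZZ$ of degree
at most $\dim T$.
\end{lemma}

\begin{proof}
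For a vector bundle $W$ on $T$, the hypercohomology of $\RH(E,\cF)\otimes W$, or of
$\RH(\cF,E)\otimes W$, is a cohomological functor of finite type in
$E\in\mathcal D^b(\cC)$. On an Ext-finite Karoubian category with a strong generator,
such functors are representable \cite[Theorem 1.3]{BV}. Hence the Euler
characteristics factor through $\Num$, and we conclude by the Riemann--Roch theorem
on $T$.
\end{proof}

The next formula is of a well-known type; case (3) is in \cite{Ma}.

\begin{lemma}\label{lem.chern}
Let $T$ be a smooth projective variety of dimension $n\geq1$, and $\cK$ a complex of
vector bundles in degrees $0,1,2$. Suppose that, outside a finite set, the fibers
have cohomology only in degree $1$, of dimension less than $n$. Suppose that at
each remaining $t$ a minimal model
$\cO_{T,t}^{h^0}\xrightarrow{\alpha}\cO_{T,t}^{h^1}\xrightarrow{\beta}\cO_{T,t}^{h^2}$
has $h^0,h^2\leq1$. Then $c_n(-\cK)$ is a sum of contributions from these $t$, and
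the contribution of $t$ is
\begin{enumerate}
\item the length of the zero scheme of $\alpha$, if $(h^0,h^1,h^2)=(1,n,0)$;
\item $(-1)^n$ times a positive integer, if $(h^0,h^2)=(0,1)$;
\item $1$, if $h^0=h^2=1$, $n$ is even, and the entries of each of $\alpha$ and
$\beta$ generate the maximal ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
Blow up $T$ over the finite set so that the ideals of entries of $\alpha$ and of
$\beta$ define divisors $E_0$ and $E_2$. (We take $E_i=0$ over $t$ if $h^i=0$.) The
pullback of $-[\cK]$ is $[W]+[\cO(E_0)]+[\cO(-E_2)]-2[\cO]$, where $W$, the first
cohomology sheaf modulo torsion, is a vector bundle of rank less than $n$. Classes
of positive degree pulled back from $T$ vanish on the $E_i$, so $c_n(W)=0$ gives
$$c_n(-\cK)=-\sum_{i=0}^n(-E_0)^iE_2^{n-i}.$$
The part of $-(-E_i)^n$ over $t$ is the Samuel multiplicity of the corresponding
ideal, and the three statements follow.
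\end{proof}

\subsection{Complete Families of Curves}

\begin{definition}
An object of $\cC_1$ is \emph{thin} if only countably many points occur as its
subquotients.
\end{definition}

Thin objects form a Serre subcategory, which is stable under $\w$ and the shift.

\begin{lemma}\label{lem.thin}
\begin{enumerate}
\item If $E$ and $F$ are pure curves and one of them is thin, then $\hom(E,F)$ is at
most the product of their lengths in $\cC_1/\cC_0$.
\item If $F$ is a thin critical curve, then $\chi(E,\nu F)=\rk E\cdot\deg F/e$ for
all $E$. In particular, $\deg F\w=\deg F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a point $P$, let $\rad_PM$ be the intersection of the kernels of all maps
$M\to P$. If $F$ is thin and critical, then its iterated radicals form a countable
cofinal system of non-zero subobjects. The endomorphism ring of $F$ in
$\cC_1/\cC_0$ is thus a division algebra of countable dimension, so it equals $k$ by
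Amitsur's argument. The quotient functor is faithful on pure curves, and (1)
follows.

(2) If $E$ is critical, then $\chi(E,F(je))\leq2$ for all $j\in\ZZ$ by (1) and (D1).
This function is affine in $j$, so $\chi(E,\nu F)=0$. The same holds for
$E\in\cC_0$, since $\nu E=0$. Hence $\chi(-,\nu F)$ is a multiple of the rank.
\end{proof}

\begin{lemma}\label{lem.complete}
Let $F$ be a point or a critical curve. There is a family $\cF$, defined over $k_0$,
over a smooth projective variety $T$ of dimension $\tau(F)$, whose generic members
are the conjugates of $F$. Each conjugate occurs for the same finite number $d_T$
of elements of $T(k)$, all of them generic. If $F$ is a curve, then all members are
pure.
\end{lemma}

\begin{proof}
Let $F$ be a critical curve. Since $\bchi(F\w(-je))<0$ for $j\gg0$, there is a
non-split extension $0\to\cO(i)\to I\to F\to0$ for some $i$ by (D1). If $I$ had a
non-zero subobject in $\cC_1$, then the quotient would be an extension of an object
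of $\cC_0$ by $\cO(i)$. It would split, and this would split $I$. So $I$ is
torsion-free of rank $1$, and embeds in some $\cO(n)$. Therefore $F\subset F_b(n)$
for some $b\in\PP(A_{n-i})$.

The condition $\Hom(F,F_b(n))\neq0$ is closed and defined over $k(F)$, so we may take
$b$ and the embedding to be defined over $k(F)$. Then $F\cong\pi(J/bA)(n)$ for a
graded right ideal $J$ containing $b$. The pairs $(b,J)$ with a fixed Hilbert
function form a projective $k_0$-scheme, which carries a family of pure curves. Let
$T$ be a resolution of the $k_0$-closure of our pair. It has dimension $\tau(F)$. If
$F$ is a point, we use the Hilbert scheme of some $A(n)$ instead.

The set of $t$ with $F_t\cong F$ is the closed set where $\Hom(F,F_t)\neq0$. Its
elements are generic because $\tau(F)=\dim T$. It therefore misses a hyperplane
section defined over $k_0$, so it is finite.
\end{proof}

\begin{lemma}\label{lem.simple}
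If $F$ is a simple curve, then $\bchi(F\w)=\bchi(F)$ and $\chi(F,F)<0$.
\end{lemma}

\begin{proof}
We may assume that $F$ is general. Take $\cF$ and $T$ as in Lemma
\ref{lem.complete}, and put $\cK_j=\RH(F(je),\cF)$. By Lemma \ref{lem.thin}, its
fibers have Euler characteristic $\chi(F,F)$. For $j\gg0$, the simple objects
$F(je)$ and $F\w(je)$ have the same degree as $F_t$ and larger $\bchi$, so they are
not subquotients of $F_t$. The fibers of $\cK_j$ then have cohomology only in degree
$1$. Hence $\chi(F,F)\leq0$, and $\dim T\geq n:=1-\chi(F,F)\geq1$ by (F3).

Suppose that $\bchi(F\w)\neq\bchi(F)$. A non-zero map $F_t\to F\w$ would be an
isomorphism, since $F_t$ is pure of the same degree. So $\Ext^2(F,F_t)=0$ for all
$t$, and $\dim T=n$. By Lemma \ref{lem.chern}, $c_n(-\cK_0)>0$, while
$c_n(-\cK_j)=0$ for $j\gg0$. This contradicts Lemma \ref{lem.poly}.

Suppose that $\chi(F,F)=0$. Restrict $\cF$ to a smooth projective curve $C\subset T$
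passing through a generic point. Since $\cK_j$ is exact for $j\gg0$, the linear form
$E\mapsto\deg\RH(E,\cF)$ kills $\nu F$. Each $\nu^2\cO(i)$ is a rational multiple of
$\nu F$, because both are killed by $\chi(E,-)$ for all $E\in\cC_1$. It follows that
$\deg\cF_i=O(i)$. Twist $\cF$ by a line bundle on $C$ so that it is generated over
$\cO_C\otimes A$ by finitely many global sections. Then
$h^0(C,\cF_i)\leq\rk\cF_i+\deg\cF_i=O(i)$, so these sections generate an $A$-module
of GK-dimension at most $2$. It maps onto infinitely many non-isomorphic simple
curves $F_t$, which is impossible.
\end{proof}

\section{Points}\label{sec.points}

In this section and the next, we assume that \emph{$D$ is not finite over its
center}. The purpose of this section is to find a curve which has only finitely
many point quotients, all in general position.

\subsection{Point Quotients of a Curve}

The following lemma is close to the main result of \cite{C}.

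\begin{lemma}\label{lem.pi}
For each $r$, there is a non-zero graded ideal $J_r$ of $A$ annihilating
$\Gamma_{\geq0}P$ for all points $P$ with $\bchi(P)\leq r$.
\end{lemma}

\begin{proof}
These points form a shift invariant set. If the lemma fails, then the subset
$U_a=\{P\mid H^0(P)a\neq0\}$ is non-empty for every homogeneous $a\neq0$. Since
$U_{ab}\subset U_a$, the Ore condition shows that the $U_a$ belong to a common
ultrafilter. Let $k'$ be the ultrapower of $k$, and $V$ the degreewise ultraproduct
of the $\Gamma_{\geq0}P$. This is a graded $A\otimes k'$-module with
$\dim_{k'}V_n\leq r$, and $V_0a\neq0$ for all homogeneous $a\neq0$. Finitely many
$A$-torsion elements have a common non-zero annihilator, so the quotient $W$ of $V$
by its $A$-torsion submodule is non-zero. Choose $n$ with $\dim_{k'}W_n$ maximal.
Every $0\neq a\in A_m$ maps $W_n$ bijectively onto $W_{n+m}$, so $D$ acts
$k'$-linearly on $W_n$. Thus $D$ is PI, and it is finite over its center by
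Kaplansky's theorem, a contradiction.
\end{proof}

Let $\Pi$ be the countable set of minimal primes over the ideals $J_r$. Every point
is a quotient of $\pi(A/\fp)(i)$ for some $\fp\in\Pi$ and $i\in\ZZ$, and
$\GK A/\fp\leq2$.

\begin{lemma}\label{lem.ext}
If $F$ is thin, then $\Ext^1(F,P)=0$ for all but countably many points $P$.
\end{lemma}

\begin{proof}
We may assume that $F$ is a critical curve or a point. If the lemma fails, then
uncountably many points with $\Ext^1(F,P)\neq0$ are quotients of a single critical
curve $G$, annihilated by some $\fp\in\Pi$. Let $G_n$ be the kernel of a surjection
from $G$ onto the sum of $n$ of them. By (D1),
$$\hom(G_n,F\w)=\ext^2(F,G_n)\geq n-c,\qquad c=\ext^1(F,G).$$
If $F$ is critical, then $G_n$ embeds in $F\w$ for $n>c$. So $G$ is thin, which is
false.

Let $F$ be a point. Then there is a surjection $G_n\to(F\w)^{n-c}$, with kernel
$G'$, say. After a shift, there is $0\neq v\in H^0(F\w)$. The image of the
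annihilator of $v$ is an essential graded right ideal of $A/\fp$. By the graded
Goldie theorem \cite{GS}, $vb=0$ for some $b\in A_m$ which is regular modulo $\fp$,
and we may take $m$ to be a positive multiple of $e$. Then $\Hom(F_b,F\w)\neq0$ and
$\chi(F_b,F\w)=0$, so $\Ext^1(F_b,F\w)\neq0$.

The left $A/\fp$-module $\bigoplus_iH^1(G'(i))^*$ has no non-zero submodule of
GK-dimension $\leq1$ by (D2), so $b$ acts injectively on it. This says that
$\Ext^2(F_b,G')=0$. Likewise $\Ext^2(F_b,G_n)=0$. Consequently,
$$n-c\leq\ext^1(F_b,G_n)=\hom(F_b,G_n)-\chi(F_b,G_n)\leq\hom(F_b,G)-\chi(F_b,G)$$
for all $n$, which is absurd.
\end{proof}

\begin{lemma}\label{lem.top}
An object $M\in\cC_1$ with only countably many point quotients is thin.
\end{lemma}

\begin{proof}
First suppose that every subobject of $M$ has countably many point quotients. Then
each critical subquotient has only countably many iterated radicals, and these are
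cofinal among its non-zero subobjects. So $M$ is thin.

Otherwise, let $M'$ be maximal among the subobjects with uncountably many point
quotients. Then $M/M'$ is thin by the first case. By Lemma \ref{lem.ext},
$\Hom(M,P)\to\Hom(M',P)$ is surjective for all but countably many $P$, a
contradiction.
\end{proof}

For $Z\in\cC_0$ and $e\mid m$, let $\det_Z(a)$ be the determinant of
$a:H^0(Z)\to H^0(Z(m))$. This is a polynomial on $A_m$, defined up to a scalar, and
it vanishes at $a\neq0$ exactly when $\Hom(F_a,Z)\neq0$.

\begin{lemma}\label{lem.bpf}
There is a multiple $m_1>0$ of $e$ such that, for every positive multiple $m$ of
$m_1$,
\begin{enumerate}
\item $F_a$ has finitely many point quotients for generic $a\in A_m$, and
\item $\det_Z$ is not identically zero on $A_m$ for any $Z\in\cC_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Pi_2=\{\fp\in\Pi\mid\GK A/\fp=2\}$. If $a$ is not regular modulo
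$\fp\in\Pi_2$, then $F_a$ has a critical subquotient annihilated by $\fp$. Distinct
primes give subquotients which are non-isomorphic in $\cC_1/\cC_0$, so a given $a$ is
regular modulo all but finitely many $\fp\in\Pi_2$. Taking powers, we find a multiple
$m_0$ of $e$ such that, for each $\fp\in\Pi_2$, some element of $A_{m_0}$ is regular
modulo $\fp$. Regularity is a countable intersection of open conditions. Hence, for
$m_0\mid m$, a very general $a\in A_m$ is regular modulo every $\fp\in\Pi_2$. Then
$\pi(A/(aA+\fp))\in\cC_0$ for all $\fp\in\Pi$, so $F_a$ is thin by Lemma
\ref{lem.top}.

Let $F'$ be the kernel of a surjection from $F_a$ onto a sum of $n$ distinct points.
Each of them has $\Ext^1(F_a,P)\neq0$, since $\chi(F_a,P)=0$. Thus
$n\leq\ext^1(F_a,F_a)+\hom(F',F_a\w)$, which is bounded by Lemma \ref{lem.thin}. All
generic elements of $A_m$ are conjugate, so (1) holds whenever $m_0\mid m$.

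(2) It is enough to treat points. Call $(P,n)$ good if $\det_P\neq0$ on $A_{nm_0}$.
If $(P,n)$ and $(P(nm_0),n')$ are good, so is $(P,n+n')$. By (1), $(P,1)$ is good
for $P$ outside a finite set $S$. By (D3), there is $n_0$ such that $(P,n)$ and
$(P((1-n)m_0),n)$ are good for all $P\in S$ and $n\geq n_0$.

Let $P$ be any point and $n\geq2n_0$, and consider the $j\in[0,n-1]$ with
$P(jm_0)\in S$. If there is none, then $(P,n)$ is good, by steps of length $1$. If
the first such $j$ is at most $n-n_0$, we go by steps of length $1$ to $j$, and then
by one step to $n$. Otherwise we go by one step to $j+1$, where $j$ is the last such
index, and then by steps of length $1$. So we may take $m_1=2n_0m_0$.
\end{proof}

\subsection{Transversal Curves}

We call a point $P$ \emph{moving} if $\tau(P)>0$.

\begin{lemma}\label{lem.moving}
Every moving point has $\tau(P)=1$, and there are only finitely many moving points
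up to conjugation.
\end{lemma}

\begin{proof}
Let $m$ be a positive multiple of $m_1$, and fix a generic $a\in A_{2m}$. Let $P$ be
moving. After a shift by less than $e$, we may assume that $H^0(P)\neq0$. Take a
family $\cP$ over $T$ as in Lemma \ref{lem.complete}, and put
$$\Lambda_i=\det\RH(\cO(-i),\cP)\otimes\det\RH(\cO,\cP)^{-1}\qquad(i\in e\ZZ).$$
Each $b\in A_i$ defines a section $\det(b)$ of $\Lambda_i$. Let $d(i)$ be the degree of
$\Lambda_i$ on an irreducible curve through a generic point of $T$. By Lemma
\ref{lem.poly}, $d$ is a polynomial of degree at most $2$. By Lemma \ref{lem.bpf}
(2), $0=d(0)\leq d(m)\leq d(2m)$. The curve carries two distinct conjugates of $P$,
and by (D3) some $\det(b)$ vanishes at exactly one of them. So $d\neq0$, and hence
$d(2m)>0$.

Thus the divisor of $\det(a)$ has a component $W$. It is not defined over $k_0$,
since otherwise the generic $a$ would be singular on a member defined over $k_0$,
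contrary to Lemma \ref{lem.bpf} (2). So $W$ contains generic points of $T$, and
infinitely many if $\dim T\geq2$. The corresponding members are quotients of $F_a$.
By Lemma \ref{lem.bpf} (1), $\dim T=1$, and $P$ is conjugate to one of the finitely
many point quotients of $F_a$.
\end{proof}

The field of moduli of a moving point $P$ is the function field of a curve over
$k_0$. Since $\Aut P=k^\times$, Tsen's theorem shows that $P$ descends to this field.
We therefore have a smooth projective $k_0$-curve $C$, possibly disconnected or
empty, and a family $\cP$ over $C$, such that $x\mapsto P_x$ is a bijection from the
generic points of the components of $C$ to the moving points. The composition
factors of the other members are not moving.

Let $E$ be thin. By Lemma \ref{lem.ext} and (D1), $\RH(E,\cP)$ is generically exact.
Hence
\begin{equation}\label{eq.chi}
\chi(E,P)=0\quad\text{and}\quad\chi(P,E)=\chi(E,P\w)=0\qquad\text{for all moving }P.
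\end{equation}
For $P=P_x$ moving, let $\ord_P(E)$ be the length at $x$ of the first cohomology
sheaf of $\RH(E,\cP)$ minus that of the second. It is additive in $E$. If $E$ is
pure, then the complex is given near $x$ by a square matrix of size $\hom(E,P)$
which vanishes at $x$, and $\ord_P(E)$ is the order of its determinant. In this
case, $\ord_P(E)=1$ means that $\hom(E,P)=1$ and that the non-zero map does not lift
to the first order deformation of $P$ along $C$.

\begin{definition}
A pure curve $F$ is \emph{transversal} if it has finitely many point quotients
$P^1,\dots,P^r$ $(r\geq0)$, these are moving, the fields $k(P^i)$ are pairwise
distinct, and $\ord_{P^i}(F)=1$ for all $i$.
\end{definition}

Transversal curves are thin by Lemma \ref{lem.top}. They are stable under $\w^{\pm1}$
and, by additivity, under passing to pure quotient curves.

\begin{lemma}\label{lem.trans}
There exists a transversal critical curve. A generization of a transversal critical
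curve is transversal, with the same number of point quotients.
\end{lemma}

\begin{proof}
Consider the moving points with $H^0(P)\neq0$, and let $m$ be a large multiple of
$2m_1$. By (D3) and Lemma \ref{lem.moving}, all their polynomials $\det_P$ are
irreducible. By the proof of Lemma \ref{lem.moving}, the map $x\mapsto[\det_{P_x}]$
is non-constant on each relevant component of $C$. So, up to conjugation, only
finitely many pairs $P\neq P'$ have proportional determinants. Replace $m$ by a
large multiple. These pairs are then separated by (D3), and the other pairs remain
separated, as we see by multiplying with elements given by Lemma \ref{lem.bpf} (2).

Let $a\in A_m$ be generic. By Lemma \ref{lem.bpf}, $F_a$ has finitely many point
quotients, none defined over $k_0$. If two of them had the same field $k_1$, then $a$
would lie on a subvariety of codimension $2$ defined over $k_1$. This is impossible,
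as $k_1$ has transcendence degree $1$. The divisor $\det_{P_x}(a)=0$ in $C\times A_m$
contains no fiber over $C$ and has reduced generic fibers, so it is reduced. Its
generic fiber over $A_m$ is then reduced, as $\operatorname{char}k=0$. Thus $F_a$ is
transversal, and so is any critical quotient.

Now let $F=F_{t_0}$ be a transversal critical member of a $k_0$-family $\cF$ over $T$.
Over a $k_0$-open neighborhood of $t_0$, the complex $\RH(\cF,\cP)$ on $T\times C$ has
two terms, and the divisor of its determinant is finite and \'etale over $T$. The
following conditions on $t$ are open, are defined over $k_0$, and hold at $t_0$: $F_t$
has no map to a given point defined over $k_0$; no pair of distinct elements of the
fiber of the divisor lies on a given $k_0$-curve in $C\times C$. So they all hold for
generic $t$.
\end{proof}

\section{Subobjects of a Transversal Curve}

Throughout this section, $F$ is a transversal critical curve with point quotients
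$P^1,\dots,P^r$, where $r\geq1$. We will show that its canonical degree is negative.

\subsection{Local Structure}

By \eqref{eq.chi} and (D1), a moving point $P$ and an arbitrary point $P'$ satisfy
\begin{equation}\label{eq.quiver}
\ext^1(P,P')=\hom(P,P')+\hom(P\w,P'),\qquad
\ext^1(P',P)=\hom(P',P)+\hom(P'\w,P).
\end{equation}
So the objects whose composition factors lie in the $\w$-orbit of $P$ form a block
of $\cC_0$. The $P^i$ lie in different blocks, since their fields differ.

\begin{lemma}\label{lem.sub}
There are chains $F=L^i_0\supset L^i_1\supset\cdots$ with
$L^i_n/L^i_{n+1}\cong P^i\w^n$ such that the non-zero subobjects of $F$ are exactly
the objects $F_v=\bigcap_iL^i_{v_i}$ for $v\in\NN^r$. They are transversal and
pairwise non-isomorphic, and $k(F_v)=k(F)$.
\end{lemma}

\begin{proof}
Let $P,P'$ be moving points. The Kodaira--Spencer class of $P'$ is non-zero by (F2).
Yoneda product with it is injective on $\Hom(P,P')$ and, by (D1), surjective onto
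$\Ext^2(P,P')$. Together with \eqref{eq.quiver}, this gives
$$\ord_{P'}(P)=\hom(P,P')-\hom(P\w,P').$$
By additivity and \eqref{eq.quiver}, the kernel of $F\to P^i$ is transversal, and its
point quotients are those of $F$ with $P^i$ replaced by $P^i\w$. Induction and the
block decomposition give the list of subobjects. They are non-isomorphic, since
$\hom(F_v,F)\leq1$ by Lemma \ref{lem.thin}.

There are countably many $F_v$, so $k(F_v)\subset k(F)$ by (F1). Conversely, for a
transversal curve $F'$ and a moving point $P$, we have
$\ext^1(P,F')=\hom(F',P\w)\leq1$, and this is non-zero for finitely many $P$. So $F_v$
determines $F$ up to countably many choices, and $k(F)\subset k(F_v)$.
\end{proof}

The flat deformations of the quotient $F\to F/F_v$ are parametrized by the completed
local ring of the Hilbert scheme of $\Gamma_{\geq n}F$ at $\Gamma_{\geq n}(F/F_v)$,
for $n\gg0$. This is an isolated point of that scheme, since only finitely many
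subobjects have a given value of $\bchi$. Let $l_v<\infty$ be the length of the
local ring. By the block decomposition, $l_v$ is the product of the corresponding
lengths for the quotients $F/L^i_{v_i}$.

Fix $P=P^i$, and write $L_n=L^i_n$ and $P_j=P\w^j$. Suppose for the moment that the
orbit of $P$ has finite size $p$. By \eqref{eq.quiver}, its block is the category of
finite dimensional right modules over a quotient $R$ of the complete path algebra of
the quiver with vertices $j\in\ZZ/p\ZZ$, loops $x_j$, and arrows $y_j:j\to j+1$. Put
$x=\sum x_j$, $y=\sum y_j$ and $\hat F=\varprojlim F/L_n$.

\begin{lemma}\label{lem.normal}
The arrows can be chosen so that the following hold.
\begin{enumerate}
\item In $R$, $xy-yx$ is a sum of a multiple of $y^2$ and of paths of length $\geq3$.
\item $\hat F=k[[t]]$, where $t^n$ lies at the vertex $n$, the subobject $L_n$
corresponds to $(t^n)$, and $y$ acts as $t$.
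\item There are a positive multiple $h$ of $p$ and $\delta\in k^\times$ such that
$t^n\cdot x=c_nt^{n+h}+(\text{higher terms})$ and $c_{n+p}=c_n+\delta$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a derivation $\partial$ of $k$ over $k_0$ which is non-zero on $k(P)$. Base
change along $c\mapsto c+\epsilon\,\partial c$ is an exact functor
$M\mapsto M[\epsilon]$, giving a first order deformation of every object. The
deformation $P_j[\epsilon]$ is a non-trivial deformation along $C$. Choose the
arrows so that $x$ acts on $P_j[\epsilon]$ as $\epsilon$ and $y$ acts as $0$.

(1) The Yoneda products with values in $\Ext^2(P_j,P_{j+1})\cong k$ are dual to the
quadratic part of a relation from $j$ to $j+1$, and they are non-degenerate by (D1).
If $p=1$, then there is no term $x^2$, because $P[\epsilon]$ is unobstructed. So the
quadratic part is $\alpha x_jy_j-\beta y_jx_{j+1}$ with $\alpha\beta\neq0$, plus a
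multiple of $y^2$ if $p=1$. Let $M$ be the extension of $P_j$ by $P_{j+1}$ on which
$x=0$ and $y\neq0$. On $M[\epsilon]$ we have $xy=yx=\epsilon y\neq0$, while $y^2$ and
all paths of length $3$ act as $0$. Hence $\alpha=\beta$.

(2) Since $\ord_{P_n}(L_n)=1$, the extension $L_n/L_{n+2}$ is neither split nor
isomorphic to $P_n[\epsilon]$. So $y$ acts non-trivially on it, which gives (2).

(3) If $x$ acted as $0$, then $(t^p-w)$ would define a flat quotient for every
nilpotent $w$, contradicting the finiteness of the lengths $l_v$. This applies to
every choice of arrows satisfying (2). So there is a largest $h$ such that
$t^n\cdot x=c_nt^{n+h}+\cdots$ for all $n$, and $h$ is a positive multiple of $p$.
Apply the relation (1) to $t^n$, and take the coefficient of $t^{n+h+1}$. Paths of
length $\geq3$ involving $x$ do not contribute, so $c_{n+1}-c_n$ depends only on $n$
modulo $p$. Hence $\delta=c_{n+p}-c_n$ is constant. If $\delta=0$, then we subtract
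from each $x_j$ the path $y^h$ at $j$ multiplied by $c_j$. This preserves (1) and
(2), and increases $h$. The process stops, since otherwise it would converge to a
choice with $x$ acting as $0$.
\end{proof}

Let $\varepsilon_j\in R$ be the idempotent at $j$, and let $x'=x-g(y)$, where
$g\in y^pk[[y^p]]$. Then (1) also holds for $x'$ and $y$, so the monomials $x'^iy^n$
span $\varepsilon_jR$ topologically. Hence
\begin{equation}\label{eq.span}
\varepsilon_jR/\varepsilon_j(x-g(y))R\ \text{ is generated by $\varepsilon_j$ over }k[[y]].
\end{equation}
By Nakayama's lemma, the analogue holds over an artinian local algebra $S$, for
$g\in S[[y^p]]$ with nilpotent constant term.

\begin{lemma}\label{lem.unobs}
We have $\Ext^2(F,F)=0$. Equivalently, $F\w^{-1}$ is not isomorphic to any $F_v$.
\end{lemma}

\begin{proof}
The equivalence follows from (D1). Suppose that $F\w^{-1}\cong F_v$, and take
$P=P^1$. Comparing point quotients gives $P\w^{-1}\cong P\w^{v_1}$. So the orbit is
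finite and $p\mid v_1+1$. Put
$$E=L_{h+1}\w^{-1},\qquad Z=F/L_{h+1}=k[t]/(t^{h+1}),\qquad Z'=kt^h\cong P.$$
The subobject $E\subset F\w^{-1}\cong F_v$ is some $F_{v'}$, where
$n:=v'_1=v_1+h+1$ is a positive multiple of $p$. In particular, $\ext^1(E,Z')=1$.

Since $F$ is pure, its class in $\Ext^1(Z,L_{h+1})$ restricts non-trivially to $Z'$.
By (D1), $\Ext^1(E,Z')\to\Ext^1(E,Z)$ is non-zero, hence injective. So every map
$E\to Z/Z'$ lifts to $Z$.

Choose $x'=x-g(y)$ with $t^n\cdot x'=0$; then $g=c_ny^h+\cdots$. By \eqref{eq.span},
$(t^n)\cong\varepsilon_0R/\varepsilon_0x'R$. Maps from $E$ to an object of the block
therefore correspond to vectors at the vertex $0$ which are killed by $x'$. In $Z$,
$$1\cdot x'=(c_0-c_n)t^h=-(n\delta/p)\,t^h\neq0,\qquad t^h\cdot x'=0.$$
So the vector $1\in Z/Z'$ defines a map which does not lift, a contradiction.
\end{proof}

\begin{lemma}\label{lem.zeta}
Let $z(n)=\sum l_v$, the sum being over all $v$ with $\bchi(F/F_v)=n$. Then $z(n)$
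agrees with a quasi-polynomial for all $n\geq0$.
\end{lemma}

\begin{proof}
The series $\sum z(n)q^n$ is a product over the $P^i$ of the series
$\sum_nl_nq^{\bchi(F/L_n)}$, where $l_n$ is the length attached to $F/L_n$. It is
enough to show that each factor is a rational function of negative degree whose
poles are roots of unity.

Suppose that the orbit of $P$ is infinite. Then the tangent space $\Hom(L_n,F/L_n)$
vanishes, so $l_n=1$. Also $\bchi(P_n)$ is periodic, because $\w$ permutes the
finitely many conjugacy classes of moving points. The claim follows.

Suppose that the orbit has size $p$, and put $b=\lfloor n/p\rfloor$. Over an artinian
local algebra $S$, the flat deformations of $(t^n)$ which are stable under $y$ and the
$\varepsilon_j$ are the ideals $(f)\subset S[[t]]$, where
$$f=t^n+w_1t^{n-p}+\dots+w_bt^{n-bp}$$
and the $w_i$ are nilpotent. By \eqref{eq.span}, $(f)$ is stable under $x$ if and only
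if $f\cdot x\in(f)$. This gives $b$ equations, namely the coefficients of $t^{n-ip}$,
$1\leq i\leq b$, in the remainder of $f\cdot x$ modulo $f$.

Give $w_i$ the weight $ip$. By Lemma \ref{lem.normal} (3), the $i$-th equation begins
in weight $h+ip$, and the initial parts are the coefficients of the remainder of
$(\delta/p)\,t^{h+1}f'$ modulo $f$. Their only common zero in $k^b$ is the origin,
because a polynomial $f$ dividing $t^{h+1}f'$ has no non-zero root. So they form a
regular sequence, and
$$l_n=\prod_{i=1}^b\frac{h+ip}{ip}=\binom{b+h/p}{b}.$$
Therefore
$$\sum_nl_nq^{\bchi(F/L_n)}
=\frac{\sum_{i=0}^{p-1}q^{\bchi(F/L_i)}}{\bigl(1-q^{\bchi(F/L_p)}\bigr)^{1+h/p}},$$
which has negative degree.
\end{proof}

\subsection{The Canonical Degree}

\begin{theorem}\label{thm.neg}
Suppose that $D$ is not finite over its center. If $F$ is a transversal critical
curve having a point quotient, then $\bchi(F)<\bchi(F\w^{-1})$.
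\end{theorem}

\begin{proof}
By Lemma \ref{lem.trans}, we may assume that $F$ is general. By Lemma
\ref{lem.unobs}, $\tau(F)=m:=1-\chi(F,F)$, and $m\geq1$ since $k(P^1)\subset k(F)$.
By \eqref{eq.chi} and Lemmas \ref{lem.sub} and \ref{lem.unobs}, every $F_v$ satisfies
$\ext^1(F_v,F_v)=\tau(F_v)=m$.

Suppose that $n_0:=\bchi(F)-\bchi(F\w^{-1})\geq0$, and put $d=\deg F$. Consider the
objects
$$F\w^{-1}\qquad\text{and}\qquad F_v(je)\quad
\bigl(j\geq0,\ \bchi(F/F_v)=n_0+jd\bigr).$$
They all have degree $d$, the same value of $\bchi$, and $\tau=m$. For each of their
conjugacy classes, choose a family $\cF$ over $T$ as in Lemma \ref{lem.complete}, and
put
$$f_T(j)=\frac1{d_T}\,c_m\bigl(-\RH(\cF,F(je))\bigr).$$
By Lemma \ref{lem.poly}, $f_T$ is a polynomial of degree at most $m$. By Lemma
\ref{lem.thin}, \eqref{eq.chi} and (D1), the fibers of the complex have Euler
characteristic $1-m$. We compute $f_T(j)$ for $j\geq0$ by Lemma \ref{lem.chern}.

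A non-zero map $F_t\to F(je)$ is injective, since $F$ is critical and $F_t$ is pure
of the same degree. So such a map exists exactly when $F_t\cong F_v(je)$ for some $v$
with $\bchi(F/F_v)=n_0+jd$, and it is then unique up to a scalar. Similarly,
$\Ext^2(F_t,F(je))\cong\Hom(F\w^{-1}(je),F_t)^*$ is non-zero exactly when $j=0$ and
$F_t\cong F\w^{-1}$, since a non-zero map has a cokernel in $\cC_0$ with
$\bchi=-jd$. By Lemma \ref{lem.unobs}, these two events never occur together. Each of
the objects in question has $\tau=m$, so it occurs in exactly one of our families,
at $d_T$ generic points.

Suppose that $F_t\cong F_v(je)$. By (F2), $\cF$ is a universal deformation at $t$. The
zero scheme of the first differential is the locus over which the inclusion
$F_v\to F$ deforms. A deformed inclusion is unique up to a unit and has flat
cokernel. So this scheme parametrizes the deformations of the quotient $F\to F/F_v$,
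and $t$ contributes $l_v$. The points with $F_t\cong F\w^{-1}$ contribute non-zero
numbers of the same sign. Hence
$$\sum_Tf_T(j)=z(n_0+jd)\quad(j\geq1),\qquad\sum_Tf_T(0)\neq z(n_0).$$

If $f_T\neq0$, then $f_T(j)\neq0$ for some $0\leq j\leq m$, so the family over $T$
contains one of finitely many of the objects above. Thus only finitely many $f_T$
are non-zero, and their sum is a polynomial. Since $n_0\geq0$, Lemma \ref{lem.zeta}
shows that $z(n_0+jd)$ is a quasi-polynomial for all $j\geq0$. Two quasi-polynomials
which agree for $j\geq1$ also agree at $j=0$, a contradiction.
\end{proof}

\begin{example}
Let $A$ be a $3$-dimensional quadratic Sklyanin algebra whose translation has infinite
order, and $F$ a general line module. Then $e=d=1$, $r=3$, $T=\PP^2$ and
$z(n)=\binom{n+2}2$ for $n\geq0$. This polynomial vanishes at $n=-1,-2$ and takes the
value $1$ at $n=-3$. The last value is the contribution of $F\w^{-1}$, and it locates
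the canonical degree $n_0=-3$ of a line.
\end{example}

\section{Surfaces of Non-negative Kodaira Dimension}

In this section, we first study surfaces having both a simple curve and a
pluricanonical section, and then prove the main results.

\subsection{Canonical Covers}

\begin{lemma}\label{lem.nef}
Let $F$ be a general simple curve, or a curve as in Theorem \ref{thm.neg}. Then
$\chi(E,F)\leq0$ for all $E\in\cC_1$.
\end{lemma}

\begin{proof}
We have $\tau(F)\geq1$, by Lemma \ref{lem.simple} and (F3) in the first case. Two
conjugates of $F$ which are isomorphic in $\cC_1/\cC_0$ have a common non-zero
subobject, so they have the same field $k(F)$ (by Lemma \ref{lem.sub} in the second
case). Conjugation moves $k(F)$ and the fields of the point quotients away from any
given finite set of fields. So some conjugate $F'$ satisfies
$\Hom(E,F')=0=\Hom(F',E\w)$. Then $\chi(E,F)=\chi(E,F')\leq0$.
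\end{proof}

\begin{lemma}\label{lem.bound}
Suppose that there is a simple curve and that $H^0(\w^n)\neq0$, where $n\geq1$. Then
$h^0(\w^{ni})=1$ for all $i\geq0$, and there is a constant $c$ such that
$h^0(\w^{ni}(m))\leq cm^2$ for all $i\geq0$ and $m\geq1$.
\end{lemma}

\begin{proof}
Let $F$ be a general simple curve. Let $I$ be torsion-free of rank $1$ with
$V=H^0(I)\neq0$, and put $d(I)=d=\chi(\cO,F)-\chi(I,F)$. We claim that
$\dim V\leq(d+1)^2$.

For $0\neq v\in V$, the cokernel $E_v$ of $v:\cO\to I$ lies in $\cC_1$, and
$d=-\chi(E_v,F)\geq0$. The space $\Hom(E_v,F(je))$ is the kernel of the map
$\Hom(I,F(je))\to H^0(F(je))$, which depends linearly on $v$. We have
$\Ext^2(I,F(je))=0$ by (D1). So by Lemma \ref{lem.thin} (2), for $j\gg0$, the source
is non-zero, and its dimension is at least that of the target minus $d$. Hence the
determinantal locus in $\PP(V)$ where $\Hom(E_v,F(je))\neq0$ meets every closed
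subvariety of dimension $\geq d+1$, in codimension at most $d+1$. If
$\dim V>(d+1)^2$, then $d+1$ of these loci have a common element $v$. Then $E_v$ maps
onto a sum of $d+1$ distinct objects $F(je)$. Lemmas \ref{lem.nef} and
\ref{lem.simple} give $d\geq-(d+1)\chi(F,F)\geq d+1$, a contradiction. This proves the
claim.

A non-zero section of $\w^n$ and Lemma \ref{lem.nef} give
$d(\w^{n(i+1)}(m))\geq d(\w^{ni}(m))$. The sums of the two sides over $e$ consecutive
values of $m$ are equal, by Lemma \ref{lem.simple} applied to shifts of the curves
$F\w^j$. So $d(\w^{ni}(m))=d(\cO(m))$, which is $O(m)$, and is $0$ for $m=0$.
\end{proof}

Let $\cR=\bigoplus_{i,m\in\ZZ}H^0(\w^i(m))$. This is a $\ZZ^2$-graded domain. It embeds
in the ring $\cQ$ defined in the same way with morphisms in $\cC/\cC_1$. The non-zero
homogeneous elements of $\cQ$ are invertible, and its part with $i=0$ is $Q$.

\begin{lemma}\label{lem.cover}
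If a non-zero $s\in H^0(\w^n)$, $n\geq1$, is central in $\cR$, then there is no simple
curve.
\end{lemma}

\begin{proof}
Suppose that there is one. By Lemma \ref{lem.bound}, we may scale $s$ to be defined
over $k_0$. It defines a natural transformation $\theta:\mathrm{id}\to\w^n$ commuting
with $\w$ and the shift. Let $\tilde\cC$ be the category of pairs $(M,\psi_M)$, where
$\psi_M:M\to M\w$ has $n$-fold composite $\theta_M$. This is $\tails\tilde A$, where
$$\tilde A=k\oplus\bigoplus_{m\geq1}\bigoplus_{i=0}^{n-1}H^0(\w^{-i}(m))
\subset\cR/(s-1).$$
The algebra $\tilde A$ is finite over $A$ on both sides. So it is strongly noetherian
and its local cohomology can be computed over $A$ \cite[Theorem 8.3]{AZ}, and we may
use Subsection \ref{sub.fam} for it. The forgetful functor has the exact left adjoint
$M\mapsto\bigoplus_{0\leq i<n}M\w^{-i}$ (induction) and the exact right adjoint
$M\mapsto\bigoplus_{0\leq i<n}M\w^{i}$ (coinduction).

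\emph{Step 1: duality.} Let $M,N\in\tilde\cC$, with $\psi_M$ invertible. Then $M$ is a
direct summand of the object induced from $M$, and $\Ext^i_{\tilde\cC}(M,N)$ is the
subspace of $\Ext^i_\cC(M,N)$ fixed by $\gamma(f)=(\psi_Nf\psi_M^{-1})\w^{-1}$. Here
$\gamma^n=1$. Define $\gamma'(g)=\psi_M^{-1}(g\w)\psi_N$ on $\Ext^{2-i}_\cC(N,M)$. Then
$g\circ\gamma(f)=\gamma(\gamma'(g)\circ f)$. By the trace identity in (D1), the form
$u\mapsto\tr_M(\psi_Mu)$ on $\Ext^2_\cC(M,M)$ is $\gamma$-invariant. So $\gamma$ and
$\gamma'$ are adjoint under the perfect pairing $\tr_M(\psi_Mgf)$. Consequently,
\begin{equation}\label{eq.cy}
\Ext^2_{\tilde\cC}(M,N)^*\cong\Hom_{\tilde\cC}(N,M),
\end{equation}
and the Yoneda pairing on $\Ext^1_{\tilde\cC}(M,M)$ is non-degenerate. From now on,
Ext groups are taken in $\tilde\cC$.

\emph{Step 2: a complete family.} Let $F$ be a general simple curve with
$H^0(F)\neq0$. If $\theta_F=0$, then $F\w^n$ is a quotient of the cokernel of $s$. This
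fails for a suitable conjugate, so we may assume that $\theta_F$ is invertible. Take a
simple subobject of the object induced from $F$, and let $G$ be a general
generization of it. Then $G$ is simple in $\tilde\cC$ of dimension $1$, and $\psi_G$ is
invertible. Put $q=\ext^1(G,G)$.

Let $G'$ be a deformation of $G$ over $S=k[t]/(t^i)$. Its relative Ext complex has a
minimal model $S\to S^q\to S$, whose first map vanishes since the identity lifts. The
complex computing the absolute groups $\Ext^*(G',G')$ consists of free
$S\otimes S$-modules, and its restriction to the diagonal is the relative complex,
since $S$ is self-dual. So the relative $\Ext^2$ is
$\Ext^2(G',G')\otimes_{S\otimes S}S$. By \eqref{eq.cy}, this is dual to
$\End_S(G')=S$, so the second map vanishes too. Thus the relative $\Ext^1$ over
$k[t]/(t^{i+1})$ surjects onto that over $k[t]/(t^i)$. By the $T^1$-lifting theorem
\cite{K}, this implies that $\Def(G)$ is smooth, so $\tau(G)=q$.

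A critical quotient of $G$ in $\cC$ embeds in some $F_b(i)$, so $G$ embeds in the pure
object coinduced from $F_b(i)$. The proof of Lemma \ref{lem.complete} now gives a
family $\cG$ of pure objects of $\tilde\cC$ over a smooth projective variety $T$ of
dimension $q$, in which $G$ occurs at $d_T>0$ generic points and nowhere else.

\emph{Step 3: the Chern number.} Put $\cK_j=\RH(G(je),\cG)$. All the $G(je)$ are
summands of induced objects, so they are built in a bounded number of steps from the
object induced from a strong generator. As in Lemma \ref{lem.num}, their Euler
classes span a finite dimensional space. For a vector bundle $W$ on $T$, the integer
$\chi(T,\cK_j\otimes W)=\chi\bigl(G(je),R\Gamma(T,\cG\otimes W)\bigr)$ is a linear
function of the Euler class of $G(je)$, and so are its translates in $j$. These
translates therefore generate a lattice of finite rank. They grow polynomially as
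$j\to-\infty$, because the Ext groups are summands of Ext groups in $\cC$. By
Kronecker's theorem, they are quasi-polynomials.

After replacing $e$ by a multiple, the Chern character of $\cK_j$ is thus polynomial
in $j$ modulo numerical equivalence. The Euler characteristic of the fibers has
degree at most $1$ in $j$, and is at most $2$ by \eqref{eq.cy}. So it has the constant
value $2-q$. For $j>0$, the simple object $G(je)$ is not a subquotient of any $G_t$,
so by \eqref{eq.cy} the fibers have cohomology only in degree $1$. Hence $q\geq2$, and
$c_q(-\cK_j)=0$ for all $j$.

For $j=0$, the exceptional fibers are those with $G_t\cong G$. At such a point the
Kodaira--Spencer map is bijective and the Yoneda pairing is non-degenerate, so the
entries of each differential generate the maximal ideal. Since the composite of the
differentials is $0$, the pairing is alternating, and $q$ is even. Lemma
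\ref{lem.chern} (3) gives $c_q(-\cK_0)=d_T>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem.ruled}
Let $B$ be a finitely generated connected graded algebra with $A\subset B\subset Q$
and $\GK B=3$. If $B$ has a graded automorphism no positive power of which is scalar,
then $D\cong K(t;\sigma,\delta)$ for a finitely generated field $K$ of transcendence
degree at most $1$.
\end{lemma}

\begin{proof}
The linear algebraic group $\GrAut B$ contains a subgroup $\Gamma\cong\mathbb G_m$ or
$\mathbb G_a$ which does not consist of scalars. Put $K=D^\Gamma$. Given
$d_1,\dots,d_r\in K$, the right ideal $\{b\in B\mid d_ib\in B\text{ for all }i\}$ is
non-zero and $\Gamma$-stable. So it contains a homogeneous eigenvector $b$ of positive
degree. Let $B'=k\langle b,d_1b,\dots,d_rb\rangle\subset B$. There is a homogeneous
$z\in B$ such that $\sum_iB'z^i$ is direct. For $\mathbb G_m$, take an eigenvector
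whose degree and weight are not proportional to those of $b$. For $\mathbb G_a$, with
generating derivation $\partial$, take $z$ with $\partial z\neq0=\partial^2z$.

Thus $\GK B'\leq2$. By \cite[Theorem 0.1]{AS}, the function field of such a graded
domain is commutative of transcendence degree at most $1$. So the same holds for $K$.
Since $A$ is strongly noetherian, $D\otimes K$ is noetherian. Hence so is $K\otimes K$,
and $K$ is finitely generated.

For $\mathbb G_m$, let $t\in D$ be an eigenvector whose weight generates the non-zero
group of weights of $D$; then $tKt^{-1}=K$. For $\mathbb G_a$, let
$t=z(\partial z)^{-1}$; then $\partial t=1$ and $[t,K]\subset K$. In both cases the
powers of $t$ are linearly independent over $K$, and $B_mb^{-1}\subset\sum_iKt^i$ for
every eigenvector $b\in B_m$. These subspaces generate $D$.
\end{proof}

\subsection{Main Results}

\begin{theorem}\label{thm.main}
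Let $\Proj A$ be a noncommutative smooth projective surface over an uncountable
algebraically closed field of characteristic $0$, and let $n\geq1$.
\begin{enumerate}
\item If $h^0(\w^n)\geq2$, then $A$ is birationally PI.
\item If the functor $\w^n$ is isomorphic to the identity of $\tails A$, then $A$ is
birationally PI.
\item If $h^0(\w^n)\geq1$, then $A$ is birationally PI or birationally ruled.
\end{enumerate}
In particular, Artin's conjecture holds for every such surface of non-negative
Kodaira dimension.
\end{theorem}

\begin{proof}
Suppose that $D$ is not finite over its center, and let $0\neq s\in H^0(\w^n)$, with
cokernel $E\in\cC_1$. By Lemma \ref{lem.trans}, there is a transversal critical curve
$F$. If it has a point quotient, then Theorem \ref{thm.neg}, applied to
$F,F\w^{-1},\dots,F\w^{1-n}$, gives
$$0<\bchi(F\w^{-n})-\bchi(F)=\sum_{i=0}^{e-1}\chi(E(-i),F).$$
This contradicts Lemma \ref{lem.nef}. So $F$ is simple, and $h^0(\w^n)=1$ by Lemma
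\ref{lem.bound}. This proves (1).

Let $\mu$ be the graded automorphism $a\mapsto s^{-1}as$ of $Q$. Suppose that some
positive power of $\mu$ is scalar. We replace $s$ by a power, and twist the bimodule
$\w$ by a scalar automorphism, which does not change the functor up to isomorphism.
We may then assume that $s$ centralizes $Q$, so that it defines a natural
transformation $\mathrm{id}\to\w^n$. Let $0\neq u\in\cQ$ have degree $(1,0)$. The
element $usu^{-1}$ corresponds to the conjugate of this transformation by $\w$, so it
lies in $H^0(\w^n)=ks$. Write $usu^{-1}=cs$. Since $s\in Du^n$ commutes with itself,
$c^n=1$. Hence $s^n$ is central in $\cR$, contradicting Lemma \ref{lem.cover}.

Thus no positive power of $\mu$ is scalar. An isomorphism of functors
$\mathrm{id}\cong\w^n$ would make $\mu$ scalar, so (2) follows.

For (3), consider the increasing unions
$$B_m=\bigcup_{i\geq0}s^{-i}H^0(\w^{ni}(m))\subset Q_m\qquad(m\geq0).$$
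By Lemma \ref{lem.bound}, $B_0=k$ and $\dim B_m\leq cm^2$ for $m\geq1$. Clearly
$\mu(B_m)\subset B_m$, so equality holds. Hence $B_ms^{-1}=s^{-1}B_m$, and it follows
that $\bigoplus_mB_m$ is a subalgebra of $Q$. For large $m$, the subalgebra generated
by $B_1,\dots,B_m$ contains $A$, is $\mu$-stable, and has GK-dimension $3$. By Lemma
\ref{lem.ruled}, $D\cong K(t;\sigma,\delta)$, and $K\neq k$ because $D$ is not
commutative.
\end{proof}

Recall that an Auslander--Gorenstein algebra $A$ is Cohen--Macaulay if the grade of
every finitely generated left or right module $M\neq0$ equals $\GK A-\GK M$.

\begin{corollary}\label{cor.gor}
Let $A$ be a strongly noetherian connected graded domain of GK-dimension $3$, which is
Auslander--Gorenstein and Cohen--Macaulay of Gorenstein parameter $\ell$. Suppose that
$A$ is a graded isolated singularity.
\begin{enumerate}
\item If $\ell\leq0$, then Artin's conjecture holds for $A$.
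\item If $\ell<0$, or if $\ell=0$ and a positive power of the Nakayama automorphism is
scalar, then $A$ is birationally PI.
\end{enumerate}
\end{corollary}

\begin{proof}
After dividing all degrees by their greatest common divisor, $A$ satisfies Definition
\ref{def.surf}, where $\w$ is $A(-\ell)$ twisted by the Nakayama automorphism. Since
$h^0(\w^n)=\dim_kA_{-n\ell}$, the result follows from Theorem \ref{thm.main}.
\end{proof}

\begin{example}
Let $S$ be a strongly noetherian Auslander regular Cohen--Macaulay connected graded
algebra with Hilbert series $(1-t)^{-4}$. Let $f\in S_d$ be a normal element such that
$A=S/(f)$ is a domain and a graded isolated singularity. Then $\ell=4-d$. So $A$ is
birationally PI if $d\geq5$, and also if $d=4$, $S$ is Calabi--Yau and $f$ is central.
\end{example}

\begin{remark}
Corollary \ref{cor.gor} (2) does not extend to $\ell=1$, as the third Veronese algebra
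of a generic $3$-dimensional Sklyanin algebra shows. We do not know whether a surface
in Theorem \ref{thm.main} (3) can actually fail to be birationally PI.
\end{remark}

\end{document}
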